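\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[left=3cm, right=3cm, top=2.8cm, bottom=2.8cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{df}[subsection]{Definition}
\newtheorem{const}[subsection]{Construction}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sY}{\mathsf{Y}}
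\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\Off}{Off}

\begin{document}
\title[The tropical monodromy conjecture in top degree]{On the monodromy conjecture \\ for tropical Dolbeault cohomology in top degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Liu's conjecture on the monodromy map of tropical Dolbeault cohomology in bidegree $(d,0)$, for smooth proper varieties of any dimension $d$ defined over a non-archimedean local field. No assumption is made on the reduction. In the semistable case, we identify the closed $(d,0)$-forms of Chambert-Loir and Ducros with the top homology of the dual complex. The forms are built out of Milnor symbols on the strata of the special fiber, which we obtain from a spectral gap argument over large finite fields. As an application, we deduce Poincar\'e duality between the bidegrees $(d,0)$ and $(0,d)$.
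\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value, with residue field $k$. If $X$ is smooth and proper of dimension $d$ over $K$, the real differential forms of Chambert-Loir--Ducros \cite{CLD} on the Berkovich space $X^\an$ define \emph{tropical Dolbeault cohomology} groups $H^{i,j}(X)$. Liu \cite{Liu} constructed a monodromy map $N\colon H^{i,j}(X)\to H^{i-1,j+1}(X)$. He conjectured \cite[Conjecture 5.2]{Liu} that
\begin{equation}\label{eq:liu}
N^{i-j}\colon H^{i,j}(X)\longrightarrow H^{j,i}(X)
\end{equation}
is an isomorphism for all $i\geq j$, provided that $k$ is algebraic over a finite field.

For $j=0$, the target of \eqref{eq:liu} is the cohomology $H^i(X^\an,\R)$ of the underlying space \cite[Corollary 4.6]{Jel1}. The source consists of the forms which are locally linear combinations of products $d'\log|f_1|\wedge\dots\wedge d'\log|f_i|$, for invertible functions $f_1,\dots,f_i$. Surjectivity thus asks us to produce analytic functions out of topological data.

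\subsection{Closed forms of top degree}
Let us recall the earlier results. Jell proved that \eqref{eq:liu} is injective in the bidegrees $(1,0)$ and $(d,0)$, for any $k$ \cite[Proposition 3.4.11]{Jel2}. For curves, the conjecture follows from the work of Jell--Wanner \cite{JW} and Jell \cite{Jel3}. Liu proved it in bidegree $(1,0)$ for varieties with a strictly semistable model over a local field. He also proved injectivity in all bidegrees $(i,0)$ over local fields of equal characteristic \cite[Theorem 1.1]{Liu}. The hypothesis on $k$ cannot be dropped: surjectivity fails for a curve with $k=\mathbb{C}$ \cite[Remark 5.3]{Liu}.

These surjectivity results concern forms of degree one. Our main result treats forms of top degree, in every dimension:

\begin{thmalpha}[See Theorem \ref{thm:main}]\label{thm:A}
Let $K_0$ be a finite extension of $\Q_p$ or of $\F_p(\!(t)\!)$, and let $K$ be its completed algebraic closure. Let $X_0$ be a smooth, proper, geometrically connected $K_0$-scheme of dimension $d$, and set $X:=X_0\otimes_{K_0}K$. Then
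\[
N^d\colon H^{d,0}(X)\longrightarrow H^{0,d}(X)
\]
is an isomorphism.
\end{thmalpha}

It follows that the integration pairing between $H^{d,0}(X)$ and $H^{0,d}(X)$ is perfect, see Corollary \ref{cor:PD}. We stress that Theorem \ref{thm:A} falls short of the full conjecture. We do not treat the other bidegrees, nor varieties that are not defined over a local field.

In the semistable case, we can describe all the closed forms of top degree:

\begin{thmalpha}[See Theorem \ref{thm:semistable}]\label{thm:B}
Assume in addition that $X_0$ has a projective strictly semistable model, and let $\Delta$ be the dual complex of its geometric special fiber. Then there is an explicit isomorphism
\[
H_d(\Delta,\R)\xrightarrow{\ \cong\ }H^{d,0}(X),\qquad \gamma\mapsto\omega_\gamma .
\]
\end{thmalpha}

\subsection{Realizing cycles by symbols}
The form $\omega_\gamma$ is easy to write down over the interior of a $d$-simplex of $\Delta$. The difficulty is to extend it across the smaller faces. Such a face corresponds to a stratum $S$ of the special fiber, say of dimension $n$. The cycle $\gamma$ induces a weighted sum of the $n$-fold points of a normal crossing divisor on $S$, and this sum is \emph{balanced} along every one-dimensional stratum. We regard it as an element of a group $C(S)$ of corners, see Definition \ref{df:corners}. What we need is the following:

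\begin{thmalpha}[See Theorem \ref{thm:symbols}]\label{thm:C}
Let $S$ be a smooth connected projective variety of dimension $n\geq1$ over $\overline{\F}_p$. Then every balanced chain in $C(S)$ is a $\Q$-linear combination of iterated residues $\partial(f_1,\dots,f_n)$, where $f_1,\dots,f_n$ are rational functions whose divisors are supported on a common strict normal crossing divisor.
\end{thmalpha}

For $n=1$, this says that $\mathrm{Pic}^0(S)$ is a torsion group, which is the fact behind the case of curves. For general $n$, we argue dually. A linear form on $C(S)$ that kills the residues gives, for each point $P$, a cocycle on the tuples of hyperplanes through $P$. We show that the cocycles at distinct points of a linear section are almost orthogonal, if one averages over the sections that split completely over a large finite field. This forces each of them to be trivial.

The idea of proving the vanishing of real cohomology by such an inequality goes back to Garland \cite{Gar}. The monodromy computation that we need is of a well-known kind, see Harris \cite{Har} and Entin \cite{Ent}. We pass from it to an operator bound by the fourth moment criterion for quasi-random graphs \cite{CGW}, which Tao also combined with the Lang--Weil estimates in \cite{Tao}.

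In Section \ref{sec:split}, we count the completely split sections. In Section \ref{sec:garland}, we prove the orthogonality estimates, and in Section \ref{sec:symbols} we deduce Theorem \ref{thm:C}. In Section \ref{sec:forms}, we construct $\omega_\gamma$. In Section \ref{sec:descent}, we remove the semistability assumption by descent along an alteration.

\subsection{Notation}
From now on, $k:=\overline{\F}_p$. A \emph{smooth divisor} on a smooth $k$-variety $S$ is a nonempty effective divisor which is smooth as a scheme. It need not be connected. A finite family of smooth divisors is \emph{transversal} if, for every $j$, the scheme-theoretic intersection of any $j$ of its members is empty or smooth of codimension $j$. Its \emph{strata} are the connected components of these intersections, including $S$ itself.

We write $\E$ for the average over a finite set. For a tuple $\sigma$, we write $\sigma^{(i)}$ for the tuple obtained by omitting the entry of index $i$. For an alternating function $g$ on $l$-tuples, we set $\delta g(\sigma):=\sum_{i=0}^l(-1)^ig(\sigma^{(i)})$, where $\sigma=(a_0,\dots,a_l)$. Our references for forms on Berkovich spaces are \cite{CLD} and \cite{Gub}.

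\section{Completely split hyperplane sections}\label{sec:split}

Let $S$ be a smooth connected projective $k$-variety of dimension $n\geq1$. Let $L$ be the fifth power of a very ample line bundle, and set $V:=H^0(S,L)$. We shall repeatedly use that every subscheme of $S$ of length at most $6$ imposes independent conditions on $V$.

\subsection{Good tuples}\label{subsec:good}
In this section and the next, we fix a transversal family $H$ on $S$, an integer $m\geq 1$, and distinct strata $Y_1,\dots,Y_s$ of $H$ of dimension $m$. Let $\mu_\alpha$ be the $L$-degree of $Y_\alpha$, and set $\mu:=\sum_\alpha\mu_\alpha$. Let $Y^\circ_\alpha$ be the complement in $Y_\alpha$ of all strata of dimension less than $m$. The $Y_\alpha^\circ$ are pairwise disjoint, and we write $Y^\circ$ for their union.

A tuple of nonzero elements of $V$ is \emph{good} if their divisors, together with $H$, form a transversal family. Every subtuple of a good tuple is good. A good $(m-1)$-tuple cuts out a smooth curve on each $Y_\alpha$, which is connected since $L$ is ample. A good $m$-tuple $\sigma$ cuts out $\mu_\alpha$ distinct points on $Y_\alpha$, all of which lie in $Y_\alpha^\circ$. We write $Z(\sigma)$ for the resulting set of $\mu$ points.

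\subsection{Finite fields}
Choose a finite field over which $S$, $L$, $H$ and all the strata are defined, and let $\F_q$ vary among its finite extensions. We set
\[
\sV:=V(\F_q),\qquad \sY_\alpha:=Y_\alpha^\circ(\F_q),\qquad \sY:=Y^\circ(\F_q).
\]
For a set $B\subset \sY$ of at most two points, let $V_B\subset V$ be the space of sections vanishing on $B$. Its group of rational points $\sV_B$ has index $q^{|B|}$ in $\sV$. The constants implied by $O(\cdot)$ depend only on $S$, $L$, $H$ and on the bounds mentioned in the statements. They never depend on $q$ or $B$.

\begin{lem}\label{lem:bertini}
Let $W\subset S$ be a smooth equidimensional closed subscheme of bounded degree. If $\dim W=0$, assume that $W\cap B=\emptyset$. Then $\dv(a)$ is transversal to $W$ for all $a\in\sV_B$ outside a subset of density $O(q^{-1})$.
\end{lem}

\begin{proof}
Failure of transversality at a given point of $W-B$ amounts to $\dim W+1$ independent linear conditions on $V_B$. At a point of $W\cap B$, it amounts to $\dim W\geq1$ conditions. Hence the bad sections lie in a proper closed subset of $V_B$. Since $(W,B)$ varies in a bounded family, this subset is contained in a hypersurface of bounded degree.
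\end{proof}

\begin{lem}\label{lem:split}
Let $C_1,\dots,C_r\subset S$ be distinct smooth, closed, geometrically connected curves defined over $\F_q$, with $r$ and their degrees bounded. Set $n_i:=\deg(L|_{C_i})-|B\cap C_i|$. Then the set of $a\in \sV_B$ whose zeros on each $C_i$ are simple and $\F_q$-rational has density
\[
\prod_i\frac{1}{n_i!}+O(q^{-1/2}).
\]
\end{lem}

\begin{proof}
Let $U\subset V_B$ be the dense open subset of sections with simple zeros on each $C_i$. Let $T\to U$ parametrize the orderings of the zeros on $C_i-B$, for all $i$. This is a torsor under the product $\prod_i\mathfrak{S}_{n_i}$ of symmetric groups. We claim that its geometric monodromy group $G$ is the whole product.

The variety of triples $(a,x,y)$, with $x\neq y$ in $C_i-B$ and $a\in V_B$ vanishing at $x$ and $y$, is a vector bundle over an irreducible variety. Thus $G$ is doubly transitive on the zeros on $C_i-B$.

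Next, choose $x\in C_i-B$ lying on no other $C_j$. Let $a_0\in V_B$ be general among the sections vanishing to order at least $2$ on $C_i$ at $x$. The count of conditions in Lemma \ref{lem:bertini}, now with subschemes of length at most $6$, shows that this order is exactly $2$, and that all other zeros of $a_0$ on the curves $C_j$ are simple. Over the strict henselization of $V_B$ at $a_0$, the simple zeros extend to sections. The double zero gives a double cover. This cover is integral, being a strict localization of the smooth variety $\{(a,y)\in V_B\times(C_i-B): a(y)=0\}$. Hence $G$ contains an element which is a transposition in the $i$-th factor and is trivial in the others. Its conjugates generate $\mathfrak{S}_{n_i}$, which proves the claim.

Thus $T$ is geometrically irreducible. It varies in a bounded family, so the Lang--Weil estimate \cite{LW} gives $|T(\F_q)|=|\sV_B|\,(1+O(q^{-1/2}))$. To conclude, note that $T(\F_q)$ maps onto the set that we are counting, with fibers of cardinality $\prod_i n_i!$.
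\end{proof}

For $\sigma\in\sV^m$, we set $\chi(\sigma):=1$ if $\sigma$ is good and $Z(\sigma)\subset\sY$, and $\chi(\sigma):=0$ otherwise. We also set
\[
\rho_B:=\prod_\alpha\frac{1}{(\mu_\alpha-|B\cap \sY_\alpha|)!}.
\]
The next result allows us to replace $\chi$ by this constant.

\begin{prop}\label{prop:random}
Let $g$ and $g'$ be real functions on $\sV_B^{m-1}$ supported on good tuples. Then for any two indices $i$ and $i'$ we have
\[
\Bigl|\E_{\sigma\in\sV_B^m}\,(\chi(\sigma)-\rho_B)\,g(\sigma^{(i)})\,g'(\sigma^{(i')})\Bigr|
\leq O(q^{-1/4})\,(\E\, g^2)^{1/2}\,(\E\, g'^2)^{1/2}.
\]
\end{prop}

\begin{proof}
The set $B$ meets no stratum of dimension less than $m$. By Lemma \ref{lem:bertini}, a good tuple of length less than $m$ therefore remains good after adding $a\in\sV_B$, except for a set of $a$ of density $O(q^{-1})$. Together with Lemma \ref{lem:split}, this gives
\begin{equation}\label{eq:first}
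\E_{a\in\sV_B}\,\chi(\tau,a)=\rho_B+O(q^{-1/2})
\end{equation}
for every good $\tau\in\sV_B^{m-1}$. The case $i=i'$ follows.

Suppose that $i\neq i'$, and fix the tuple $\nu$ formed by the other $m-2$ entries of $\sigma$. We may assume that $\nu$ is good. By the Cauchy--Schwarz inequality in $\nu$, it suffices to show that the operator on $L^2(\sV_B)$ with kernel $M(a,a'):=\chi(\nu,a,a')-\rho_B$ has norm $O(q^{-1/4})$. The fourth power of this norm is at most
\[
\mathrm{tr}\bigl((MM^*)^2\bigr)=\E_{a_1,a_2}\bigl(\E_{a'}\,M(a_1,a')M(a_2,a')\bigr)^2 .
\]
The pairs for which $(\nu,a_1,a_2)$ is not good contribute $O(q^{-1})$. For the other pairs, $(\nu,a_1)$ and $(\nu,a_2)$ cut out $2s$ distinct curves on the $Y_\alpha$. Lemmas \ref{lem:bertini} and \ref{lem:split} then give
\[
\E_{a'}\,\chi(\nu,a_1,a')\chi(\nu,a_2,a')=\rho_B^2+O(q^{-1/2}).
\]
In view of \eqref{eq:first}, the inner average is $O(q^{-1/2})$. Hence the trace is $O(q^{-1})$.
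\end{proof}

\section{A vanishing theorem for local cocycles}\label{sec:garland}

We keep the data of Section \ref{subsec:good}. An $(m+1)$-tuple vanishing at a point of $Y^\circ$ is never good. We say that it is \emph{almost good} if its subtuples of length $m$ are good, and if it cuts every stratum of dimension greater than $m$ transversally.

\begin{df}
A \emph{local cocycle} is a real function $c(\sigma,P)$, defined for the good $m$-tuples $\sigma$ and the points $P\in Z(\sigma)$, which is alternating in $\sigma$ and satisfies
\begin{equation}\label{eq:cocycle}
\sum_{i=0}^m(-1)^ic(\sigma^{(i)},P)=0
\end{equation}
for every $P\in Y^\circ$ and every almost good $(m+1)$-tuple $\sigma$ vanishing at $P$. Its \emph{trace} is the function $\mathrm{Tr}\,c(\sigma):=\sum_{P\in Z(\sigma)}c(\sigma,P)$.
\end{df}

\subsection{Cochains over a finite field}
Let $C^l$ be the space of real functions $g(\tau,P)$, for $P\in \sY$ and $\tau\in\sV_P^l$, which are alternating in $\tau$. We equip it with the inner product whose norm is given by
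\begin{equation}\label{eq:norm}
\|g\|^2:=q^{-m}\sum_{P\in\sY}\E_{\tau\in \sV_P^l}\,g(\tau,P)^2
=q^{l-m}\,\E_{\tau\in\sV^l}\sum_{P\in \sY,\ \tau(P)=0}g(\tau,P)^2 .
\end{equation}
We write $g_\alpha$ for the product of $g$ with the indicator function of $P\in \sY_\alpha$. We have the operator $\delta\colon C^l\to C^{l+1}$, and the operator $h\colon C^{l+1}\to C^l$ given by $hg(\tau,P):=\E_{a\in\sV_P}\,g(a,\tau,P)$. They satisfy
\[
\delta h+h\delta=1\ \text{ on }C^m,\qquad hh=0,\qquad\|hg\|\leq\|g\|,\qquad \langle\delta g,g'\rangle=(l+1)\langle g,hg'\rangle .
\]

Let $\cZ\subset C^m$ be the subspace of functions that are supported on good tuples and satisfy \eqref{eq:cocycle} for all rational $P$ and all rational almost good $\sigma$ vanishing at $P$. Let $\cB\subset\cZ$ be the subspace of functions that are given on good tuples by
\[
(\sigma,P)\mapsto\delta t_\alpha(\sigma)\qquad\text{for }P\in\sY_\alpha,
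\]
for some alternating functions $t_1,\dots,t_s$ on $\sV^{m-1}$.

\begin{lem}\label{lem:primitive}
Let $c\in\cZ$ and $b:=hc$. Then $b$ is supported on good tuples, and $\|c-\delta b\|=O(q^{-1/2})\|c\|$. If $c$ is orthogonal to $\cB$, then
\begin{equation}\label{eq:mean}
\sum_{P\in\sY_\alpha,\ \tau(P)=0}b(\tau,P)=0
\end{equation}
for every $\alpha$ and every $\tau\in\sV^{m-1}$.
\end{lem}

\begin{proof}
The first claim holds since subtuples of good tuples are good. For the second, we have $\|c-\delta b\|=\|h\delta c\|\leq\|\delta c\|$. The function $\delta c$ vanishes on almost good tuples. Hence its norm is at most $m+1$ times the norm of the function
\[
(a,\sigma,P)\mapsto c(\sigma,P)\cdot 1_{(a,\sigma)\text{ is not almost good}} .
\]
If $\sigma$ is good and $P\in Z(\sigma)$, then Lemma \ref{lem:bertini} shows that $(a,\sigma)$ is almost good for all $a\in\sV_P$ outside a set of density $O(q^{-1})$. This gives the bound.

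For the last claim, let $t_\alpha(\tau)$ be the left-hand side of \eqref{eq:mean}, and regard $t=(t_\alpha)$ as an element of $C^{m-1}$. Since $c$ is supported on good tuples and is orthogonal to $\cB$, we get
\[
0=\langle \delta t,c\rangle=m\langle t,b\rangle=mq^{-1}\,\E_\tau\sum_\alpha t_\alpha(\tau)^2. \qedhere
\]
\end{proof}

\subsection{Correlations}
We consider two bilinear forms on $C^m$:
\begin{align*}
\Diag(c,c')&:=\E_{\sigma\in\sV^m}\,\chi(\sigma)\sum_{P\in Z(\sigma)}c(\sigma,P)c'(\sigma,P)\\
&\phantom{:}=q^{-m}\sum_{P\in\sY}\E_{\sigma\in\sV_P^m}\,\chi(\sigma)c(\sigma,P)c'(\sigma,P),\\
\Off(c,c')&:=\E_{\sigma\in\sV^m}\,\chi(\sigma)\sum_{P\neq Q\in Z(\sigma)}c(\sigma,P)c'(\sigma,Q)\\
&\phantom{:}=q^{-2m}\sum_{P\neq Q\in\sY}\E_{\sigma\in\sV_{P,Q}^m}\,\chi(\sigma)c(\sigma,P)c'(\sigma,Q).
\end{align*}
By \eqref{eq:norm}, they are bounded by $\|c\|\|c'\|$ and $\mu\|c\|\|c'\|$, respectively. We write $\rho_\alpha$ for the value of $\rho_{\{P\}}$ at $P\in\sY_\alpha$. It is positive and independent of $q$.

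\begin{lem}\label{lem:diag}
For $c,c'\in\cZ$, we have
\[
\Diag(c,c')=\sum_\alpha\rho_\alpha\langle c_\alpha,c'_\alpha\rangle+O(q^{-1/4})\|c\|\|c'\|.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:primitive}, we may replace $c$ and $c'$ by $\delta hc$ and $\delta hc'$ in the two main terms. Expand the coboundaries, apply Proposition \ref{prop:random} with $B=\{P\}$, and sum the errors over $P$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}\label{lem:off}
If $c\in\cZ$ is orthogonal to $\cB$, then $\Off(c,c)=O(q^{-1/4})\|c\|^2$.
\end{lem}

\begin{proof}
Set $b:=hc$. By Lemma \ref{lem:primitive}, it suffices to bound $\Off(\delta b,\delta b)$. Expand the coboundaries, and use Proposition \ref{prop:random} to replace $\chi$ by $\rho_{\{P,Q\}}$. The error is at most $O(q^{-1/4})$ times
\[
q^{-2m}\sum_{P\neq Q}\E_{\tau\in\sV_{P,Q}^{m-1}}\,b(\tau,P)^2
=q^{-m-1}\sum_P\E_{\tau\in\sV_P^{m-1}}\,b(\tau,P)^2\cdot\#\{Q\neq P:\tau(Q)=0\}.
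\]
This is $O(\|b\|^2)$, since a good $\tau$ cuts out curves of bounded degree on the $Y_\alpha$.

The constant $\rho_{\{P,Q\}}$ depends only on the strata containing $P$ and $Q$. It thus remains to bound, for all $\alpha,\beta,i,i'$, the sum
\[
\Sigma:=q^{-2m}\sum_{P\in\sY_\alpha,\ Q\in\sY_\beta,\ P\neq Q}\E_{\sigma\in\sV_{P,Q}^m}\,b(\sigma^{(i)},P)\,b(\sigma^{(i')},Q).
\]

Suppose that $i=i'$. Then $\Sigma=q^{-2}\,\E_{\tau\in\sV^{m-1}}\sum_{P\neq Q}b(\tau,P)b(\tau,Q)$, where $P$ and $Q$ run over the zeros of $\tau$ in $\sY_\alpha$ and $\sY_\beta$. By \eqref{eq:mean}, this equals $0$ if $\alpha\neq\beta$, and $-q^{-1}\|b_\alpha\|^2$ if $\alpha=\beta$.

Suppose that $i\neq i'$. For $\nu\in\sV_{P,Q}^{m-2}$, set $\bar b(\nu,P,Q):=\E_{a\in\sV_{P,Q}}\,b(a,\nu,P)$. The inner average in $\Sigma$ equals $\pm\E_\nu\,\bar b(\nu,P,Q)\bar b(\nu,Q,P)$. Hence
\[
|\Sigma|\leq q^{-2m}\sum_{P\neq Q\in \sY}\E_{\nu\in\sV_{P,Q}^{m-2}}\,\bar b(\nu,P,Q)^2
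=q^{-m-2}\sum_P\E_{\nu\in\sV_P^{m-2}}\sum_{Q\neq P,\ \nu(Q)=0}\bar b(\nu,P,Q)^2 .
\]
Fix $P$ and $\nu$. The function $g(a):=b(a,\nu,P)$ has mean zero on $\sV_P$, because $hb=hhc=0$. Thus $\bar b(\nu,P,Q)$ is the inner product in $L^2(\sV_P)$ of $g$ with $e_Q:=q\cdot1_{\sV_{P,Q}}-1$. Three distinct points impose independent conditions on $V$, so the $e_Q$ are pairwise orthogonal, of squared norm $q-1$. Bessel's inequality gives $\sum_Q\bar b(\nu,P,Q)^2\leq (q-1)\,\E\, g^2$. We conclude that $|\Sigma|\leq q^{-1}\|b\|^2$.
\end{proof}

\begin{thm}\label{thm:garland}
Let $c$ be a local cocycle such that $\delta\,\mathrm{Tr}\,c$ vanishes on all good $(m+1)$-tuples. Then for all sufficiently large $q$, the restriction of $c$ to the $\F_q$-rational pairs $(\sigma,P)$ belongs to $\cB$.
\end{thm}

\begin{proof}
The restriction, extended by zero, is an element of $\cZ$. Let $c'\in\cZ$ be its component orthogonal to $\cB$. We have to show that $c'=0$.

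Choose $a_0\in V$, not necessarily rational, such that $(a_0,\tau)$ is good for each of the finitely many rational good tuples $\tau$ of length at most $m$. Set $t(\tau):=\mathrm{Tr}\,c(a_0,\tau)$ for the good $\tau\in\sV^{m-1}$. By assumption, $\mathrm{Tr}\,c(\sigma)=\delta t(\sigma)$ for every good $\sigma\in\sV^m$. If $\chi(\sigma)=1$, then all the points of $Z(\sigma)$ are rational, and the sum over $Z(\sigma)$ of an element of $\cB$ is $\sum_\alpha\mu_\alpha\delta t_\alpha(\sigma)$. Hence there is an element $u\in\cB$, independent of $P$, such that
\begin{equation}\label{eq:u}
\sum_{P\in Z(\sigma)}c'(\sigma,P)=u(\sigma)\qquad\text{whenever }\chi(\sigma)=1 .
\end{equation}

By \eqref{eq:u} and the Cauchy--Schwarz inequality, we have $\Diag(u,u)\leq\mu^2\|c'\|^2$. For large $q$, Lemma \ref{lem:diag} then gives $\|u\|=O(\|c'\|)$. Using \eqref{eq:u} once more, we obtain
\[
\Diag(c',c')+\Off(c',c')=\E_\sigma\,\chi(\sigma)u(\sigma)^2=\Diag(c',u).
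\]
Each $u_\alpha$ lies in $\cB$, so $\langle c'_\alpha,u_\alpha\rangle=\langle c',u_\alpha\rangle=0$. Lemmas \ref{lem:diag} and \ref{lem:off} now yield
\[
\sum_\alpha\rho_\alpha\|c'_\alpha\|^2=O(q^{-1/4})\|c'\|^2 .
\]
For large $q$, this forces $c'=0$.
\end{proof}

\section{Balanced chains via symbols}\label{sec:symbols}

We keep $S$, $L$ and $V$ as above, but we no longer fix $H$.

\begin{df}\label{df:corners}
Let $C(S)$ be the $\Q$-vector space generated by elements $[z_1,\dots,z_n]_P$, where $P\in S(k)$ and $z_1,\dots,z_n$ is a regular system of parameters of $\cO_{S,P}$, subject to the following relations of Orlik--Solomon type \cite{OS}:
\begin{enumerate}
\item $[z_1,\dots,z_n]_P$ is alternating, and is unchanged if some $z_i$ is multiplied by a unit;
\item $\sum_{i=0}^n(-1)^i[z_0,\dots,\widehat{z_i},\dots,z_n]_P=0$ whenever all the terms are defined.
\end{enumerate}

A tuple $f_1,\dots,f_n\in k(S)^\times$ is \emph{admissible} if its divisors are supported on the union of some transversal family. In this case we set
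\[
\partial(f_1,\dots,f_n):=\sum_P\det(\mathrm{ord}_{z_j}f_i)\,[z_1,\dots,z_n]_P .
\]
Here, $P$ runs over the zero-dimensional strata of the family, and $z_1,\dots,z_n$ are local equations of the members through $P$.

Consider a transversal family and a chain $\sum_P\gamma_P[z_1,\dots,z_n]_P$, with $P$ and the $z_j$ as before. Let $\Gamma$ be a one-dimensional stratum, and order the $n-1$ members containing it. For $P\in\Gamma$, use (1) to arrange that $z_1,\dots,z_{n-1}$ define these members, in this order. The chain is \emph{balanced} if, for every $\Gamma$, the resulting coefficients satisfy $\sum_{P\in\Gamma}\gamma_P=0$.
\end{df}

\subsection{Cochains on all divisors}
A \emph{vertex} is either a smooth divisor on $S$, which we call \emph{fixed}, or a nonzero element of $V$, which we call \emph{moving}. We keep these two kinds distinct, even if they define the same divisor. An \emph{$l$-cell} $(x_1,\dots,x_l;W)$ consists of $l$ vertices whose divisors form a transversal family, and of a connected component $W$ of their intersection. An \emph{$l$-cochain} is an alternating real function on the $l$-cells. The \emph{coboundary} of an $(n-1)$-cochain $t$ is
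\[
\delta t(x;P):=\sum_{i=1}^n(-1)^{i-1}t(x^{(i)};\Gamma_i),
\]
where $x=(x_1,\dots,x_n)$ and $\Gamma_i$ is the component that contains $P$.

We consider two conditions on an $n$-cochain $c$:
\begin{enumerate}
\item[(a)] If $x=(x_0,\dots,x_n)$ and all the $(x^{(i)};P)$ are cells, then $\sum_i(-1)^ic(x^{(i)};P)=0$.
\item[(b)] Suppose that $M_1,\dots,M_n$ are formal $\Z$-linear combinations of the members of a transversal family of vertices, and that their divisors are principal. Then $\sum_Pc(M_1,\dots,M_n;P)=0$.
\end{enumerate}
In (b), we expand multilinearly and discard the terms that are not cells.

\begin{lem}\label{lem:cob}
Every coboundary satisfies \textup{(a)} and \textup{(b)}.
\end{lem}

\begin{proof}
In (a), each value of $t$ occurs twice, with opposite signs. For (b), write $M_i=\sum_xM_{ix}\,x$, and let $M_x\in\Z^n$ be the column $(M_{ix})_i$. Up to sign, the coefficient of $t(x_1,\dots,x_{n-1};\Gamma)$ is
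\[
\sum_x\det(M_{x_1},\dots,M_{x_{n-1}},M_x)\,(x\cdot\Gamma).
\]
Here, we may sum over all members $x$ of the family, as the determinant vanishes for $x=x_j$. Since the divisors of the $M_i$ are principal, we have $\sum_x(x\cdot\Gamma)M_x=0$.
\end{proof}

\begin{prop}\label{prop:cob}
Every $n$-cochain $c$ satisfying \textup{(a)} and \textup{(b)} is a coboundary.
\end{prop}

\begin{proof}
Let $0\leq j\leq n$, and suppose that $c$ vanishes on the cells with fewer than $j$ fixed vertices. We show that, after subtracting a coboundary, $c$ vanishes on the cells with at most $j$ fixed vertices. By Lemma \ref{lem:cob} and induction on $j$, this suffices.

If $j=n$, let $(D_1,\dots,D_n;P)$ be a cell, and let $a\in V$ be a general section vanishing at $P$. Condition (a) for $(a,D_1,\dots,D_n)$ gives $c(D_1,\dots,D_n;P)=0$.

Now let $m:=n-j\geq1$, and fix a transversal family $D=(D_1,\dots,D_j)$. We claim that there are real numbers $t(D,\tau;\Gamma)$, alternating in the moving $(m-1)$-tuple $\tau$, such that
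\begin{equation}\label{eq:system}
c(D,\sigma;P)=\sum_{i=1}^m(-1)^{j+i-1}t(D,\sigma^{(i)};\Gamma_i)
\end{equation}
for all cells $(D,\sigma;P)$ with $\sigma=(a_1,\dots,a_m)$ moving. Granting this, make such a choice for one ordering of each $D$. Extend $t$ to an alternating function, and let it be zero on the cells that do not have exactly $j$ fixed vertices. Then $c-\delta t$ is as required.

A linear system has a solution if each of its finite subsystems does. We may thus restrict \eqref{eq:system} to finitely many cells. Choose $e$ such that all the $L^{e}(-D_i)$ are very ample, and choose general divisors $A_i\in|L^e(-D_i)|$. Then $H:=(D_1,\dots,D_j,A_1,\dots,A_j)$ is transversal, and our finitely many tuples $\sigma$ are good for $H$. Let $Y_1,\dots,Y_s$ be the components of all the intersections $D'_1\cap\dots\cap D'_j$ with $D'_i\in\{D_i,A_i\}$. These are distinct strata of dimension $m$. For a good $\sigma$ and a point $P\in Z(\sigma)$ on $D'_1\cap\dots\cap D'_j$, set
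\[
\tilde c(\sigma,P):=c(D'_1,\dots,D'_j,\sigma;P).
\]

If $\sigma$ is an almost good $(m+1)$-tuple vanishing at $P$, then (a) applies to $(D'_1,\dots,D'_j,\sigma)$. The terms that omit some $D'_i$ vanish by hypothesis. Hence $\tilde c$ is a local cocycle.

If $(a_0,\dots,a_m)$ is good, choose general $b_1,\dots,b_j\in V$, and apply (b) to
\[
D_1+A_1-eb_1,\ \dots,\ D_j+A_j-eb_j,\quad a_1-a_0,\ \dots,\ a_m-a_0 .
\]
The terms that involve some $b_i$ have fewer than $j$ fixed vertices, so they vanish. What is left is the equation $\delta\,\mathrm{Tr}\,\tilde c(a_0,\dots,a_m)=0$.

We may now apply Theorem \ref{thm:garland}, with $\F_q$ so large that our finitely many pairs $(\sigma,P)$ are rational. It provides alternating functions $t_\alpha$ with $\tilde c(\sigma,P)=\delta t_\alpha(\sigma)$ for $P\in\sY_\alpha$. We solve our finite subsystem by setting $t(D,\tau;\Gamma):=(-1)^jt_\alpha(\tau)$, where $Y_\alpha$ is the component of $D_1\cap\dots\cap D_j$ that contains $\Gamma$.
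\end{proof}

Now, we prove Theorem \ref{thm:C}:

\begin{thm}\label{thm:symbols}
Every balanced chain in $C(S)$ is a $\Q$-linear combination of the elements $\partial(f_1,\dots,f_n)$, for admissible tuples $f_1,\dots,f_n$.
\end{thm}

\begin{proof}
Let $\varphi\colon C(S)\to\Q$ be a linear form that kills all these elements. It suffices to show that $\varphi$ kills every balanced chain. Set $c(x_1,\dots,x_n;P):=\varphi([z_1,\dots,z_n]_P)$, where $z_i$ is a local equation of $x_i$. Relation (2) of Definition \ref{df:corners} gives (a), and the assumption on $\varphi$ gives (b). Hence $c=\delta t$ by Proposition \ref{prop:cob}. The value of $\varphi$ on a chain is then a sum over the one-dimensional strata $\Gamma$, and the term of $\Gamma$ is a multiple of $\sum_{P\in\Gamma}\gamma_P$. For a balanced chain, this is zero.
\end{proof}

\section{Closed forms on semistable varieties}\label{sec:forms}

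From now on, $K_0$ and $K$ are as in Theorem \ref{thm:A}, and $d\geq1$. Raising the absolute value to a power only rescales the tropical coordinates. We may therefore assume that $\log|K^\times|=\Q$.

\subsection{Evaluating forms at points}
Let $X$ be any integral $K$-variety of dimension $d$. A \emph{symbol} on an open subset $U\subset X^\an$ is a formal $\R$-linear combination of tuples $\{f_1,\dots,f_d\}$ of invertible functions on $U$. A symbol $s$ defines a $d''$-closed $(d,0)$-form $\omega(s)$, by the rule
\[
\omega\{f_1,\dots,f_d\}:=d'\log|f_1|\wedge\dots\wedge d'\log|f_d| .
\]
Let $\cT$ be the sheaf of forms which are locally of this shape, so that $H^0(X^\an,\cT)\subset H^{d,0}(X)$.

For $x\in X^\an$ with completed residue field $\mathcal{H}(x)$, set
\[
\Lambda_x:=\bigl(\log|\mathcal{H}(x)^\times|/\Q\bigr)\otimes_\Z\R .
\]
If $f$ is invertible at $x$, we write $[f]\in\Lambda_x$ for the class of $\log|f(x)|$. Let $\cF$ be the sheaf $U\mapsto\prod_{x\in U}\bigwedge^d\Lambda_x$. A symbol $s$ defines a section $\ev(s)$ of $\cF$, by the rule $\ev\{f_1,\dots,f_d\}:=[f_1]\wedge\dots\wedge[f_d]$.

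\begin{lem}\label{lem:detect}
For a symbol $s$ on $U$, we have $\omega(s)=0$ if and only if $\ev(s)=0$. Hence $\omega(s)\mapsto\ev(s)$ identifies $\cT$ with a subsheaf of $\cF$.
\end{lem}

\begin{proof}
Let $W\subset U$ be a strictly affinoid domain, and let $f_1,\dots,f_r$ be invertible functions on $W$ that include the entries of $s$. The image $\Pi$ of $(\log|f_i|)_i\colon W\to\R^r$ is a finite union of rational polytopes of dimension at most $d$, see \cite[Corollary 6.2.2]{Ber3} or \cite[Th\'eor\`eme 3.2]{Duc}. The symbol defines a constant form $\alpha\in\bigwedge^d(\R^r)^*$. By the definition of forms on $X^\an$, we have $\omega(s)=0$ if and only if every point of $U$ has such a neighborhood $W$, with such functions, for which $\alpha$ vanishes on every polytope of $\Pi$. It thus suffices to show that $\alpha$ vanishes on these polytopes if and only if $\ev(s)$ vanishes on $W$.

For $x\in W$, let $\lambda_x\colon(\R^r)^*\to\Lambda_x$ send the $i$-th coordinate to $[f_i]$. Then $\bigwedge^d\lambda_x$ sends $\alpha$ to the value of $\ev(s)$ at $x$. Suppose that $x$ maps to the polytope $C$, and let $T_C\subset\R^r$ be the linear space parallel to $C$. A rational linear form that vanishes on $T_C$ takes a constant rational value on $C$. Hence $\lambda_x$ factors through $T_C^*$, which proves one implication.

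For the other, choose a point of $C$ that lies on no rational affine hyperplane, except for those containing $C$. Let $x\in W$ be a preimage. Then $T_C^*\to\Lambda_x$ is injective, and so is its $d$-th exterior power. Hence $\alpha$ vanishes on $C$ if $\ev(s)$ vanishes at $x$.
\end{proof}

\subsection{Semistable models}
Let $R\subset K$ be the valuation ring of the completed maximal unramified extension of a finite extension of $K_0$. Its residue field is $k$. Let $\cX$ be a projective strictly semistable $R$-scheme, such that $X:=\cX\otimes_RK$ is connected of dimension $d$. We write $\cX_i$ for the irreducible components of the special fiber, and $\Delta$ for their dual complex. The $d$-simplices of $\Delta$ correspond to the points lying on $d+1$ components, which we call the \emph{corners} of $\cX$.

We have the reduction map $\red\colon X^\an\to\cX_k$, under which the preimage of a closed subset is open. If $\eta=\red(x)$ and $g\in\cO_{\cX,\eta}$, then $g$ is defined near $x$ and $|g(x)|\leq1$, with equality exactly when $g$ is a unit.

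\begin{lem}\label{lem:near}
Let $x\in X^\an$ and $\eta:=\red(x)$, and let $g_1,\dots,g_l\in\cO_{\cX,\eta}^\times$.
\begin{enumerate}
\item If $\sum_ig_i$ is not a unit, then for every $y$ near $x$ there are $i\neq j$ with $|g_i(y)|=|g_j(y)|$. In particular, two units with the same image in $k(\eta)$ have the same absolute value near $x$.
\item If $l$ exceeds the transcendence degree of $k(\eta)$ over $k$, then $[g_1]\wedge\dots\wedge[g_l]=0$ in $\bigwedge^l\Lambda_y$ for every $y$ near $x$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the inequality $|\sum_i g_i|<\max_i|g_i|$ holds at $x$, and hence near $x$. It cannot hold at a point where the $|g_i|$ are distinct.

In (2), the residues of the $g_i$ are algebraically dependent. Hence some nonempty sum of distinct monomials in the $g_i$, with coefficients in $R^\times$, is not a unit. By (1), two of these monomials have the same absolute value at $y$. This is a nontrivial linear relation among the $[g_i]$.
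\end{proof}

\begin{const}\label{const:form}
Let $\gamma\in H_d(\Delta,\R)$. Since $\dim\Delta\leq d$, this is just a cycle. It assigns to each corner $P\in\cX_{i_0}\cap\dots\cap\cX_{i_d}$ a number $\gamma(P;i_0,\dots,i_d)$, alternating in the indices. Let $t_i\in\cO_{\cX,P}$ be a local equation of $\cX_i$. We define $e_\gamma\in H^0(X^\an,\cF)$ by
\[
e_\gamma(y):=\gamma(P;i_0,\dots,i_d)\,[t_{i_1}]\wedge\dots\wedge[t_{i_d}]\qquad\text{if $\red(y)$ is the corner $P$,}
\]
and by $e_\gamma(y):=0$ if $\red(y)$ is not a corner. The product $t_{i_0}\cdots t_{i_d}$ is a uniformizer of $R$ times a unit, so $\sum_j[t_{i_j}]=0$ in $\Lambda_y$. It follows that $e_\gamma(y)$ does not depend on the order of the indices.
\end{const}

\begin{prop}\label{prop:form}
The section $e_\gamma$ belongs to the subsheaf $\cT$.
\end{prop}

\begin{proof}
We may assume that $\gamma$ is rational. Fix $x\in X^\an$, and let $Z$ be the closure of $\eta:=\red(x)$. We work inside the open neighborhood $\red^{-1}(Z)$ of $x$, where only the corners $P\in Z$ contribute to $e_\gamma$. Number the components so that $\cX_0,\dots,\cX_r$ are those containing $Z$. Let $S$ be the component of their intersection that contains $Z$. It is smooth and projective, of dimension $n:=d-r$. At a corner $P\in Z$, we write $t_0,\dots,t_r$ for local equations of $\cX_0,\dots,\cX_r$, and $t_{r+1},\dots,t_d$ for local equations of the other $n$ components through $P$. The latter are units at $\eta$.

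If $Z\neq S$, then $\dim Z<n$, so $e_\gamma$ vanishes near $x$ by Lemma \ref{lem:near}(2). If $Z=S$ and $n=0$, then $e_\gamma$ is a multiple of $\ev\{t_1,\dots,t_d\}$ near $x$. We may thus assume that $Z=S$ and $n\geq1$.

Choose local equations $\theta_1,\dots,\theta_r\in\cO_{\cX,\eta}$ of $\cX_1,\dots,\cX_r$. They are invertible near $x$, and we set $\Theta:=[\theta_1]\wedge\dots\wedge[\theta_r]$. We define a linear map $\Psi$ from $C(S)$ to the stalk $\cF_x$ by sending $[z_1,\dots,z_n]_P$ to the germ of
\[
y\mapsto\begin{cases}\Theta\wedge[\tilde z_1]\wedge\dots\wedge[\tilde z_n]&\text{if }\red(y)=P,\\0&\text{otherwise,}\end{cases}
\]
where $\tilde z_i\in\cO_{\cX,P}$ lifts $z_i$. The $\tilde z_i$ are units at $\eta$, so this germ is independent of the lifts by Lemma \ref{lem:near}(1).

Let us check the relations of Definition \ref{df:corners}. Relation (1) holds since units of $\cO_{\cX,P}$ have absolute value one on $\red^{-1}(P)$. In the situation of (2), we have $\sum_{i=0}^nu_iz_i=0$ for some units $u_i\in\cO_{S,P}^\times$. By Lemma \ref{lem:near}(1), two of the classes $[\tilde z_i]$ agree at each $y\in\red^{-1}(P)$ near $x$. The alternating sum of the wedge products is $([\tilde z_1]-[\tilde z_0])\wedge\dots\wedge([\tilde z_n]-[\tilde z_0])$, so it vanishes at $y$. Thus $\Psi$ is well defined.

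Next, let $f_1,\dots,f_n$ be an admissible tuple on $S$, and choose lifts $\tilde f_i\in\cO_{\cX,\eta}^\times$. We claim that
\begin{equation}\label{eq:psi}
\Psi(\partial(f_1,\dots,f_n))=\ev\{\theta_1,\dots,\theta_r,\tilde f_1,\dots,\tilde f_n\}\quad\text{in }\cF_x .
\end{equation}
Cover $S$ by finitely many affine open subsets $\cU\subset\cX$, such that each member of the transversal family has an equation $z_j$ on $\cU\cap S$. There we have $f_i=u_i\prod_jz_j^{m_{ij}}$ with $u_i$ a unit, provided that we take the members to be connected. Lift $u_i$ and $z_j$ to $\cU$. By Lemma \ref{lem:near}(1), we have $|\tilde f_i|=|\tilde u_i|\prod_j|\tilde z_j|^{m_{ij}}$ near $x$. If $y$ is near $x$ and $\red(y)\in\cU\cap S$, then $[\tilde f_i]=\sum_jm_{ij}[\tilde z_j]$, where we only need to sum over the $z_j$ that vanish at $\red(y)$. If there are fewer than $n$ of these, then $[\tilde f_1]\wedge\dots\wedge[\tilde f_n]=0$. If there are $n$, then $\red(y)$ is a zero-dimensional stratum, and the wedge product is the corresponding determinant times the wedge product of the $[\tilde z_j]$. This proves \eqref{eq:psi}.

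Finally, the nonempty divisors $S\cap\cX_i$ for $i>r$ form a transversal family on $S$. Consider the chain
\[
\gamma_S:=\sum_{P}\gamma(P;0,\dots,r,i_{r+1},\dots,i_d)\,[t_{r+1}|_S,\dots,t_d|_S]_P\in C(S),
\]
where $P$ runs over the corners on $S$ and $t_j$ defines $\cX_{i_j}$. It is balanced because $\gamma$ is a cycle. For $1\leq i\leq r$, the quotient $t_i/\theta_i$ is a unit at $\eta$. Hence $[t_i/\theta_i]\wedge[t_{r+1}]\wedge\dots\wedge[t_d]=0$ near $x$, by Lemma \ref{lem:near}(2). It follows that $\Psi(\gamma_S)$ is the germ of $e_\gamma$ at $x$. By Theorem \ref{thm:symbols} and \eqref{eq:psi}, this germ lies in $\cT_x$.
\end{proof}

We write $\omega_\gamma\in H^0(X^\an,\cT)$ for the form that corresponds to $e_\gamma$. We arrive at Theorem \ref{thm:B}:

\begin{thm}\label{thm:semistable}
For $\cX$ as above, the maps
\[
H_d(\Delta,\R)\xrightarrow{\gamma\mapsto\omega_\gamma}H^0(X^\an,\cT)\subset H^{d,0}(X)\xrightarrow{N^d}H^{0,d}(X)
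\]
are all isomorphisms.
\end{thm}

\begin{proof}
Let $P$ be a corner. The interior of the corresponding simplex of the skeleton contains a point $y$ for which $\log|t_{i_1}(y)|,\dots,\log|t_{i_d}(y)|$ are $\Q$-linearly independent modulo $\Q$. We have $\red(y)=P$, and $e_\gamma(y)$ determines $\gamma(P;i_0,\dots,i_d)$. Hence the first map is injective. The map $N^d$ is injective for every smooth proper $K$-variety, by \cite[Proposition 3.4.11]{Jel2} (see also \cite[Remark 1.2]{Liu}).

On the other hand, $H^{0,d}(X)\cong H^d(X^\an,\R)$ by \cite[Corollary 4.6]{Jel1}, and $X^\an$ deformation retracts onto its skeleton $\Delta$ by \cite[Theorem 5.2]{Ber1}. Thus the two outer spaces have the same finite dimension.
\end{proof}

\section{Removing the semistability assumption}\label{sec:descent}

We shall use that the support of a $(d,0)$-form on an integral variety of dimension $d$ consists of points lying over the generic point, see \cite[Lemme 3.2.5]{CLD} or \cite[Corollary 5.12]{Gub}. We regard such points as absolute values on the function field.

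\begin{prop}\label{prop:descent}
Let $\pi\colon X''\to X$ be a surjective morphism of proper integral $K$-varieties of dimension $d$. Assume that the extension $F''/F$ of function fields is normal, and that $G:=\mathrm{Aut}(F''/F)$ acts on $X''$. Then every $G$-invariant form $\omega''\in H^0(X''^{\an},\cT)$ is the pullback of a form in $H^0(X^\an,\cT)$.
\end{prop}

\begin{proof}
The map $\pi^\an$ is surjective, and the maps $\Lambda_{\pi(y)}\to\Lambda_y$ are injective. By Lemma \ref{lem:detect}, pullback is injective on local sections of $\cT$. Hence the question is local on $X^\an$. Let $x\in X^\an$. Since $\pi^\an$ is a closed map, it suffices to find a symbol $s_0$ near $x$ such that $\omega''=\pi^*\omega(s_0)$ near every preimage of $x$.

If $x$ does not lie over the generic point, we take $s_0=0$. Otherwise, the preimages of $x$ are the extensions of $x$ to $F''$, and $G$ permutes them transitively. It thus suffices to treat one preimage $y$.

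Write $\omega''=\omega(s)$ near $y$. If $|f(y)-f'(y)|<|f(y)|$, then $|f|=|f'|$ near $y$. As $F''$ is dense in $\mathcal{H}(y)$, we may therefore assume that the entries of $s$ lie in $F''$. At every point, two of the numbers $|f|$, $|1-f|$ and $1$ agree, so $[f]\wedge[1-f]=0$. By Lemma \ref{lem:detect}, the germ of $\omega(s)$ at $y$ depends only on the class of $s$ in $K_d^M(F'')\otimes\R$.

Let $G_y$ be the stabilizer of $y$, and let $F'$ be its fixed field. The sum $\sum_{g\in G_y}gs$ is the image of the norm of $s$ in $K_d^M(F')\otimes\R$. Since $\omega''$ is invariant, we may thus assume that the entries of $s$ lie in $F'$. Now $F'$ is the decomposition field of $y$ over $F''^G$, so $F''^G$ is dense in $F'$. Moreover, $F''^G$ is purely inseparable over $F$. After approximating the entries of $s$, raising them to a power and dividing by the resulting integer, we obtain the required symbol $s_0$ with entries in $F$.
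\end{proof}

We can now complete the proof of Theorem \ref{thm:A}:

\begin{thm}\label{thm:main}
Let $X_0$ be a smooth, proper, geometrically connected $K_0$-scheme of dimension $d$, and set $X:=X_0\otimes_{K_0}K$. Then $N^d\colon H^{d,0}(X)\to H^{0,d}(X)$ is an isomorphism.
\end{thm}

\begin{proof}
Injectivity is \cite[Proposition 3.4.11]{Jel2}. For surjectivity, apply de Jong's theorem \cite[Theorem 6.5]{dJ} to a proper flat model of $X_0$. We obtain an alteration $X'\to X$, where $X'$ has a projective strictly semistable model as in Section \ref{sec:forms}. Let $F''$ be a normal closure of $K(X')$ over $K(X)$, with automorphism group $G$. Choose a proper model $X''$ of $F''$ which dominates $X'$ and on which $G$ acts. For instance, take the normalization in $F''$ of the closure of the image of $\mathrm{Spec}\,F''$ in $\prod_{g\in G}X'$. Let $\pi\colon X''\to X$ be the induced map.

We first claim that $\pi^*$ is injective on $H^{0,d}(X)\cong H^d(X^\an,\R)$. Let $\ell\neq p$ be a prime. By \cite[Theorem 1.1]{Ber2}, the natural map
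\begin{equation}\label{eq:ber}
H^d(X^\an,\Q)\otimes\Q_\ell\longrightarrow H^d_\et(X,\Q_\ell)
\end{equation}
is injective, because $X$ is defined over a local field. The map $\pi^*$ is nonzero on $H^{2d}_\et(X,\Q_\ell)$, so it is injective on $H^d_\et(X,\Q_\ell)$ by Poincar\'e duality for $X$. The claim follows from the naturality of \eqref{eq:ber}.

Now let $\xi\in H^{0,d}(X)$. By Theorem \ref{thm:semistable}, its pullback to $X'$ equals $N^d\omega'$ for some $\omega'\in H^0(X'^{\an},\cT)$. Let $\omega''$ be the average over $G$ of the pullback of $\omega'$ to $X''$. The monodromy map commutes with pullbacks \cite[Lemma 3.2]{Liu}, and $\pi^*\xi$ is invariant. Hence $\pi^*\xi=N^d\omega''$. By Proposition \ref{prop:descent}, we have $\omega''=\pi^*\omega$ for some $\omega\in H^{d,0}(X)$. Then $\pi^*(\xi-N^d\omega)=0$, so $\xi=N^d\omega$ by the claim.
\end{proof}

\begin{cor}\label{cor:PD}
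In the situation of Theorem \ref{thm:main}, the pairing
\[
H^{d,0}(X)\times H^{0,d}(X)\longrightarrow\R,\qquad(\omega,\xi)\mapsto\int_{X^\an}\omega\wedge\xi
\]
is a perfect pairing of finite-dimensional vector spaces. In particular, $H^{d,0}(X)$ is dual to $H^d(X^\an,\R)$.
\end{cor}

\begin{proof}
The pairing is well defined by the Stokes formula of \cite{CLD}. The two spaces have the same finite dimension, by Theorem \ref{thm:main} and the injectivity of \eqref{eq:ber}. By \cite[Lemma 3.2]{Liu}, we have $N^d\omega=d!\,J\omega$, where $J$ exchanges $d'$ and $d''$. On a maximal cell of a tropical chart, write $\omega=f\,d'x_1\wedge\dots\wedge d'x_d$. Then $\omega\wedge J\omega$ has density $f^2$, up to a sign that depends only on $d$. The tropical multiplicities are positive, so $\int\omega\wedge N^d\omega\neq0$ for $\omega\neq0$.
\end{proof}

\end{document}
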